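\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{eucal}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\mf}{\mathfrak}
\newcommand{\g}{\mf{g}}
\newcommand{\h}{\mf{h}}
\newcommand{\kk}{\mf{k}}
\newcommand{\s}{\mf{s}}
\newcommand{\wg}{\widehat{\g}}
\newcommand{\wh}{\widehat{\h}}
\newcommand{\wk}{\widehat{\kk}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\tW}{\widetilde{\W}}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\ce}{\check{\epsilon}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ev}{ev}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
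\newtheorem{cor}[thm]{Corollary}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exm}[thm]{Example}

\begin{document}

\title{Level-rank duality for W-algebras of classical type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a level-rank duality for the simple $W$-algebra of a classical Lie
algebra at any admissible level and a nilpotent element of Jordan type
$(q^m,1^s)$. Here $q$ is the denominator of the suitably normalized level, and
$m$, $s$ are arbitrary. The duality identifies an affine coset of the
$W$-algebra with a diagonal coset for a dual classical group or for
$OSp(1|2l)$. Its smallest case corresponds to the isomorphism of Arakawa, Lam
and Yamada between $\widehat{\mf{sl}}_2$-parafermion algebras and minimal
series $W$-algebras. It follows that every diagonal coset of type $A$ with one
admissible and one positive integral level is an affine coset of a simple
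$W$-algebra.
\end{abstract}

\maketitle

\section{Introduction}

For an integer $k\ge2$, the parafermion vertex operator algebra
$K(\mf{sl}_2,k)$ consists of the vectors of the simple affine vertex operator
algebra $L_k(\mf{sl}_2)$ that commute with the Cartan current. There are
isomorphisms
\begin{equation}\label{eq:ALY}
\W_{k+1,k+2}(\mf{sl}_k)\cong K(\mf{sl}_2,k)\cong
\big(L_1(\mf{sl}_k)\otimes L_1(\mf{sl}_k)\big)^{\mf{sl}_k[t]},
\end{equation}
where the algebra on the left is a minimal series $W$-algebra. The first is the
main theorem of Arakawa, Lam and Yamada \cite{ALY}, and the second is due to
Lam \cite{Lam}.

One may view $L_k(\mf{sl}_2)$ as the $W$-algebra of Jordan type $(1,1)$. From
this point of view \eqref{eq:ALY} has been extended to the type $(2,1)$ in
\cite{ACL1} and to $(q,1)$ in \cite{Lin,CL1}. For the hook type $(q,1^s)$ it
takes the form of a conformal embedding \cite[Theorem 6.2]{CFLN}.
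Orthosymplectic hook types are treated in \cite{CKL1,CL2}. The general results
among these rest on universal two-parameter vertex algebras, which are built by
computing operator products. Such algebras have also been constructed for two
long Jordan blocks \cite{CKL2,CKL3}. In this paper we treat any number of long
blocks, for all classical Lie algebras and all admissible levels.

Let $k$ be an admissible level for $\mf{sl}_n$, $\mf{so}_n$ or $\mf{sp}_n$. In
type $A$ we add a Heisenberg field and work with $\mf{gl}_n$. Write the shifted
level $\psi$ of the following table as $p/q$ in lowest terms, and let $f$ have
Jordan type $(q^m,1^s)$ with $m\ge1$.
\[
\begin{array}{c|c|c|c|c|c}
\g&\psi&q&r&H&G'\\\hline
\mf{gl}_n&k+n&\text{any}&p-n&GL_r&GL_s\\
\mf{so}_n&k+n-2&\text{odd}&p-n+2&O_r&O_s\\
\mf{so}_n&k+n-2&\text{even}&p-n&Sp_r&O_s\\
\mf{sp}_n&2k+n+2&\text{odd}&p-n-2&Sp_r&Sp_s\\
\mf{sp}_n&2k+n+2&\text{even}&p-n&O_r&Sp_s
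\end{array}
\]
For odd $r$, the symbol $Sp_r$ stands for $OSp(1|r+1)$. Let $\h$ be the Lie
(super)algebra of $H$. We write $\W(\g,f;\psi)$ and $L(\h;\psi)$ for the simple
$W$-algebra and the simple affine vertex algebra of shifted level $\psi$. Let
$\F$ be the algebra of free fermions in $m$ copies of the natural $H$-module,
together with their duals in type $A$. Our main result,
Theorem \ref{thm:main}, is the isomorphism
\begin{equation}\label{eq:main}
\W(\g,f;\psi)^{G'[[t]]}\cong\big(\F\otimes L(\h;\psi-m)\big)^{H[[t]]}.
\end{equation}
We exclude the critical value $\psi=m$, which can occur only for $q=1$. For
$H=O_2$ the Heisenberg algebra $L(\h;\psi-m)$ has to be replaced by a conformal
extension, which we do not determine. For $s=0$ the left side of
\eqref{eq:main} is the whole rectangular $W$-algebra. For
$\g=\mf{gl}_2$ and $q=m=s=1$ we recover \eqref{eq:ALY}, using the coset theorem
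of \cite{ACL2}.

For $q=1$ and an ordinary group $H$, \eqref{eq:main} is the classical
level-rank duality, which comes from free fermions in the tensor product of the
two natural modules \cite{Fr,Has,JL}. For $q\ge2$ we replace these fermions by
fields of conformal weight $q/2$, which we find inside a $W$-superalgebra. The
Drinfeld--Sokolov reduction for $f$ lowers the weight of some of their
components to $1/2$. These components split off as $\F$, and the remaining
factor contains an algebra of the original kind with $n$ replaced by $s$.

Several ideas in the proof come from earlier work. Adamovi\'c, M\"oseneder
Frajria, Papi and Per\v{s}e \cite{AMPP} studied conformal embeddings in affine
vertex superalgebras, which is the case $q=2$ of our construction.
Section \ref{sec:char} develops their fusion rule argument by means of the
particle-hole picture of classical level-rank duality. The use of the invariant
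bilinear form to prove that an embedding is conformal follows \cite{AMP}. For
the appearance of free fields in iterated reductions, see \cite{CKLSS} and the
references there.

There are also related results. The case $r=0$ of \eqref{eq:main} concerns
collapsing levels, for which see \cite{AvEM}. Other coset descriptions of
rectangular $W$-algebras have been proposed in physics \cite{CH,CHU}. A
level-rank duality of ribbon categories at admissible levels of type $A$ is
given in \cite{CGY}.

Section \ref{sec:pre} fixes notation. Section \ref{sec:char} gives a condition
under which an affine vertex algebra is a full commutant, and
Section \ref{sec:W} collects what we need about $W$-algebras. In
Section \ref{sec:ext} we construct the fields of weight $q/2$ and reduce them.
Section \ref{sec:id} contains the proof of \eqref{eq:main} and its
consequences. A central charge is computed in Appendix \ref{app}.

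\section{Preliminaries}\label{sec:pre}

Traces, dimensions and exterior powers are taken in the super sense, and $\Pi$
denotes parity reversal. A vertex operator superalgebra $(B,\om)$ is assumed to
be $\frac12\Z_{\ge0}$-graded, with finite dimensional weight spaces $B_\Delta$
and $B_0=\C\1$. Parity need not be determined by weight. Such an algebra has a
unique simple quotient.

If $L(1)B_1=0$, then $B$ has a unique invariant bilinear form with
$(\1,\1)=1$, and its radical is the maximal ideal \cite{Li,AMP}. Automorphisms
preserve the form. For a quasi-primary vector $a$ of weight $\Delta$, the
adjoint of $a_{(j)}$ is a nonzero multiple of $a_{(2\Delta-2-j)}$. We call $B$
\emph{self-dual} if it is simple and $L(1)B_1=0$.

\subsection{Classical groups and affine vertex algebras}
A \emph{classical space} of type $\ep=0,1,-1$ and dimension $n$ is the natural
module $V$ of $G(V)=GL_n$, $O_n$, $Sp_n$, respectively. For $\ep=-1$ we allow
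odd $n\ge-1$, in which case $V=\C^{n+1|1}$ and $G(V)=OSp(1|n+1)$. An action of
this supergroup is a pair of compatible actions of its Lie superalgebra and its
even subgroup. In all cases the finite dimensional $G(V)$-modules are
completely reducible.

Let $\g=\g(V)$ be the Lie (super)algebra of $G(V)$. Put $\eta=1$ if $\ep=0$ and
$\eta=1/2$ otherwise, and set
\[
(a|b)=\eta\tr_V(ab),\qquad N_V=n-\ep .
\]
The standard weights $\delta_1,\dots,\delta_l$ are orthonormal, highest weights
of $G(V)$-modules lie in $\Z^l$, and the Weyl vector has coordinates
$\rho_i=(N_V+1)/2-i$. For $\ep\ne0$ the weights of $V$ are the $\pm\delta_i$,
together with $0$ when $N_V$ is even.

For a $\g$-module $Y$ put $\kappa_Y(a,b)=\frac12\tr_Y(ab)$. Let $\End_jV$ be
$\End V$ if $\ep=0$, and $\{a\in\End V\mid a^*=(-1)^ja\}$ otherwise. Then
$\g=\End_1V$ and
\begin{equation}\label{eq:End}
\begin{aligned}
\dim\End_jV&=\eta n\big(n+(-1)^j\ep\big),\\
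\kappa_{\End_jV}(a,b)&=\big(n+2(-1)^j\ep\big)(a|b)-\tr a\tr b .
\end{aligned}
\end{equation}
Here and below, terms with a factor $\tr a$, $a\in\g$, are absent for
$\ep\ne0$.

The affine vertex algebra of \emph{shifted level} $\psi\ne0$ is defined by
\[
a_{(0)}b=[a,b],\qquad a_{(1)}b=\psi(a|b)-\kappa_\g(a,b).
\]
Its simple quotient is $L(\g;\psi)$. The Sugawara vector $\om_\g$ has central
charge
\begin{equation}\label{eq:sug}
c(V,\psi)=\dim\g-12|\rho|^2/\psi,\qquad 12|\rho|^2=\eta N_V(N_V^2-1).
\end{equation}
Put $\wg_-=t^{-1}\g[t^{-1}]$, and call a vector \emph{singular} if $t\g[t]$
kills it. Let $Y$ be a $\wg$-module. On a constituent of highest weight
$\lambda$, either in the space of singular vectors of $Y$ or in $Y/\wg_-Y$, the
operator $(\om_\g)_{(1)}$ acts by
\begin{equation}\label{eq:casimir}
(\lambda|\lambda+2\rho)/2\psi .
\end{equation}
The numerator is an integer, and it is positive for $\lambda\ne0$.

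\subsection{Invariants}
Let $G$ be a product of groups $G(V)$. An \emph{action of shifted level $\psi$}
of $G$ on $B$ is an action by automorphisms together with an equivariant
homomorphism from the affine vertex algebra to $B$. We require that the
currents $a\in\g$ are primary of weight one and that their zero modes give the
differential of the action. We put $B^{G[[t]]}=(B^{\g[t]})^G$.

The second part of the next lemma is known; compare \cite{ACK}.

\begin{lem}\label{lem:inv}
Assume that $\psi>0$ or $\g=0$.

$(1)$ Let $Y$ be a graded $\wg$-module of shifted level $\psi$ with a
compatible $G$-action, with finite dimensional weight spaces and weights
bounded below. Then $Y^{G[[t]]}$ is a functorial direct summand of $Y$, and it
projects isomorphically onto $(Y/\wg_-Y)^G$. In particular
$Y\mapsto Y^{G[[t]]}$ is exact.

$(2)$ If $G$ acts on a self-dual $B$ with shifted level $\psi$, then the form
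of $B$ is nondegenerate on $B^{G[[t]]}$, and $(B^{G[[t]]},\om-\om_\g)$ is
self-dual.
\end{lem}

\begin{proof}
Let $S=(\om_\g)_{(1)}$, so that $[S,a_{(j)}]=-ja_{(j)}$. By
\eqref{eq:casimir} and induction on the weight, the eigenvalues of $S$ are
nonnegative on $Y$ and positive on $\wg_-Y$. The generalized kernel of $S$
therefore consists of singular vectors, and $\g$ acts trivially on it by
\eqref{eq:casimir}. So it equals $Y^{\g[t]}$ and projects isomorphically onto
$(Y/\wg_-Y)^\g$. Taking invariants of the finite group of components gives (1).
Part (2) follows because $S$ is self-adjoint and $G$ preserves the form.
\end{proof}

\subsection{Free fermions}
Let $V$, $U$ be classical spaces of dimensions $n$, $r$. If both have type $0$,
put $E(V,U)=(V\otimes U^*)\oplus(V^*\otimes U)$. If both have nonzero type, put
$E(V,U)=V\otimes U$. For $a_i\in\g(V)$ and $b_i\in\g(U)$ we have
\begin{equation}\label{eq:kE}
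\kappa_{E(V,U)}(a_1+b_1,a_2+b_2)=r(a_1|a_2)+n(b_1|b_2)
-\tr a_1\tr b_2-\tr a_2\tr b_1 .
\end{equation}

If the types are equal, $E(V,U)$ has a nondegenerate invariant supersymmetric
form. Let $\F(V,U)$ be the associated free field algebra, generated by
$\Pi E(V,U)$ in weight $1/2$. It is self-dual, with central charge $\eta nr$.
It contains currents $a^\F$ for $a\in\g(V)\oplus\g(U)$, and $a^\F_{(1)}b^\F$ is
given by \eqref{eq:kE}. If a vertex operator superalgebra $B$ contains
$\F=\F(V,U)$ with its generators in weight $1/2$, then $B=\F\otimes B'$, where
$B'$ is the commutant of $\F$ \cite{GS,KW1}.

\section{A characterization of affine vertex algebras as commutants}
\label{sec:char}

Let $q$ be a positive integer, and let $V$, $U$ be classical spaces for which
$E=E(V,U)$ is defined. Write $G=G(V)$, $H=G(U)$, $\kk=\g\oplus\h$, $N=N_V$ and
$R=N_U$. In this section we work under the following hypothesis, which is
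symmetric in $V$ and $U$.

\begin{hyp}\label{hyp:A}
$(1)$ The integer $p=N+R$ is positive and prime to $q$.

$(2)$ $A$ is a vertex operator superalgebra with an action of $G\times H$ of
shifted level $p/q$, and its conformal vector is $\om_\g+\om_\h$.

$(3)$ There is an equivariant map $\Pi E\to A_{q/2}$ whose image consists of
singular vectors, and $A$ is generated by this image and the currents.
\end{hyp}

Our aim is to compute $A^{H[[t]]}$. Let $A^0$ be the subalgebra generated by
the currents. Let $A^{d+1}$ be the span of the $e_{(j)}v$ with $e\in\Pi E$,
$j\in\Z$ and $v\in A^d$. We have
\begin{equation}\label{eq:comm}
[a_{(i)},e_{(j)}]=(ae)_{(i+j)},\qquad a\in\kk .
\end{equation}
Hence each $A^d$ is a $\wk$-module with weights in $dq/2+\Z$, and
$A=\sum_dA^d$.

For a dominant weight $(\lambda,\nu)$ of $\kk$, put $u=\lambda+\rho_V$ and
$v=\nu+\rho_U$. A \emph{step} replaces $(\lambda,\nu)$ by a dominant weight
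$(\lambda+\alpha,\nu+\beta)$, where $(\alpha,\beta)$ is a weight of $E$ such
that
\begin{equation}\label{eq:step}
z+z'\equiv p/2\pmod p,\qquad
z=(u|\alpha)+\tfrac12|\alpha|^2,\quad z'=(v|\beta)+\tfrac12|\beta|^2 .
\end{equation}

\begin{lem}\label{lem:steps}
Every highest weight of $A^d/\wk_-A^d$ is reached from $(0,0)$ in $d$ steps.
The conformal weights of this quotient lie in $dq/2+q\Z$.
\end{lem}

\begin{proof}
The case $d=0$ is clear. Let $Y$ be a graded $\kk$-stable complement of
$\wk_-A^d$ in $A^d$. Then $A^d=\mathcal U(\wk_-)Y$. By \eqref{eq:comm}, the
quotient $A^{d+1}/\wk_-A^{d+1}$ is spanned by the images of the $\kk$-linear
maps $e\otimes y\mapsto e_{(j)}y$. So each of its highest weights has the form
$(\lambda+\alpha,\nu+\beta)$, with $(\lambda,\nu)$ a highest weight of $Y$ and
$(\alpha,\beta)$ a weight of $E$.

By \eqref{eq:casimir} the two conformal weights differ by $q(z+z')/p$, and this
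number must lie in $q/2+\Z$. Now $z\in N/2+\Z$ and $z'\in R/2+\Z$, so
$z+z'-p/2$ is an integer. Since $p$ is prime to $q$, we obtain
\eqref{eq:step}, and the difference lies in $q/2+q\Z$.
\end{proof}

\begin{lem}\label{lem:particles}
Let $G\ne O_2$, and suppose that $(\lambda,0)$ is reached from $(0,0)$ by
steps. Then either $\lambda=0$, or the types are nonzero and
$\lambda=(R+1)\delta_1$.
\end{lem}

\begin{proof}
We may assume that $U\ne0$ and that $\g$ has rank $l\ge1$.

Suppose first that the types are $0$. On the circle $\mathbb R/p\Z$, put
particles at the points $u_i$ and holes at the points $v_j+p/2$. At the start
these $p$ points are distinct. For $(\alpha,\beta)=\pm(\delta_i,-\delta_j)$,
condition \eqref{eq:step} reads $u_i\pm1\equiv v_j+p/2$. Thus a step exchanges
a particle and a hole. The integer $u_1-u_l$ starts below $p$, changes by at
most one in a step, and never equals $p$. So it stays below $p$. When $\nu=0$,
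it follows that the $u_i$ are $l$ consecutive elements of the set
$\{\rho_1,\dots,\rho_l\}+p\Z$. Steps preserve $\sum\lambda_i+\sum\nu_j$, so
$\sum u_i=\sum\rho_i$. Hence $\lambda=0$.

Suppose now that the types are nonzero, and let $\|y\|$ be the distance from
$y$ to $p\Z$. Put particles at the points $\|u_i\|$ and holes at the points
$\|p/2-v_j\|$. At the start the particles occupy distinct points
$\le(N-1)/2$, and the holes occupy distinct points $\ge(N+1)/2$. If
$\alpha\ne0$, a particle moves from $\|z-\frac12\|$ to $\|z+\frac12\|$. If
$\beta\ne0$, a hole moves from $\|z+\frac12\|$ to $\|z-\frac12\|$, by
\eqref{eq:step}. If $\alpha=0$ or $\beta=0$, then $z\equiv0$ or $z\equiv p/2$,
and these two points coincide. Hence the set of occupied points never changes,
and no point is occupied twice.

Let $l\ge2$. The integer $u_1+|u_2|$ starts at $N-2<p$ and changes by at most
one in a step. It never equals $p$, since $\|u_1\|\ne\|u_2\|$. So it stays
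below $p$. This gives $u_1<p$, $\|u_1\|>|u_2|$, and $\|u_i\|=|u_i|$ for
$i\ge2$.

Let $l=1$. Since $G\ne O_2$, we have $\rho_1=1$ or $\rho_1=1/2$. In the first
case $u_1$ is an integer which never equals $p$, because the point $0$ is
unoccupied. In the second case a step from $u_1=p-\frac12$ to $p+\frac12$ would
have $z=p$, and hence $\beta\ne0$. A particle and a hole would then both lie at
$1/2$. So again $u_1<p$.

When $\nu=0$, the particles occupy the points $\rho_i$. We conclude that
$u_i=\rho_i$ for $i\ge2$ and that $u_1\in\{\rho_1,p-\rho_1\}$. Finally,
$p-2\rho_1=R+1$.
\end{proof}

\begin{lem}\label{lem:det}
Suppose that the types are nonzero, $\g\ne0$ and $U\ne0$. Then $(A/\wk_-A)^H$
has no nonzero vector of $\g$-weight $(R+1)\delta_1$ and conformal weight
$(R+1)q/2$.
\end{lem}

\begin{proof}
For $e,e'\in\Pi E$ and $j\ge0$, the vector $e_{(j)}e'\in A^2$ has weight less
than $q$. By Lemma \ref{lem:steps} it lies in $A^0$. Filter $A$ by the
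subspaces $A^0+\dots+A^d$. The modes of $\Pi E$ then supercommute on the
associated graded space. So the $d$-th graded piece of $A/\wk_-A$ is a quotient
of $\bigwedge^d(t^{-1}E[t^{-1}])$.

The given $\g$-weight requires $d\ge R+1$. The given conformal weight then
requires $d=R+1$ and allows only the modes $e_{(-1)}$. Thus the weight space in
question is a quotient of $\bigwedge^{R+1}U$. Let $r=\dim U$. For $H=O_r$ this
module is the determinant. For $H=Sp_r$ with $r$ even it is zero. For
$H=OSp(1|r+1)$ the number $R+1$ is odd, so $-1\in H$ acts by $-1$. In no case
is there an invariant.
\end{proof}

\begin{thm}\label{thm:commutant}
Assume Hypothesis \ref{hyp:A}. If $G\ne O_2$, then $A^{H[[t]]}$ is generated by
the currents of $\g$.
\end{thm}

\begin{proof}
The case $U=0$ is trivial, so let $U\ne0$ and $D=A^{H[[t]]}$. By
Lemma \ref{lem:inv}, $D/\wg_-D\cong(A/\wk_-A)^H$. The highest weight
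$((R+1)\delta_1,0)$ has conformal weight $(R+1)q/2$ by \eqref{eq:casimir}. So
the three preceding lemmas leave only the highest weight $(0,0)$, which has
conformal weight $0$. Hence $D=\mathcal U(\wg_-)\1$.
\end{proof}

\begin{exm}\label{ex:free}
Let $q=1$, let $V$ and $U$ have the same type $\ep$, and let $p>0$. For
$\ep\ne0$ put $A(V,U)=\F(V,U)$. For $\ep=0$ put $A(V,U)=\F(V,U)\otimes\pi$,
where $\pi$ is generated by a Heisenberg field $J$ with $J_{(1)}J=1$. By
\eqref{eq:End} and \eqref{eq:kE}, the currents $a^\F+(\tr a)J$, $a\in\kk$, have
shifted level $p$. Then $A(V,U)$ satisfies Hypothesis \ref{hyp:A}.

Indeed, the equality $\om=\om_\kk$ is the symmetric space theorem \cite{GNO},
whose proof also covers $OSp$. The quartic terms of $T=\om-\om_\kk$ cancel by
the Jacobi identity in $\g(V\oplus U)=\kk\oplus E$, and the terms containing
$J$ cancel directly. So $T$ is a sum of vectors $e_{(-2)}e'$. Such a sum is
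determined by the action of $T_{(1)}$ on $\Pi E$, which is zero by
\eqref{eq:casimir}.
\end{exm}

\section{$W$-algebras}\label{sec:W}

\subsection{Universal $W$-superalgebras}
Let $\s$ be $\mf{gl}(X)$ with $\dim X\ne0$, or a simple algebra $\mf{osp}(X)$,
with the form $\eta\tr_X$ as before. Let $\{f^+,2x,f\}$ be an even
$\mf{sl}_2$-triple with centralizer $\s^\natural$. We write $H_f$ for the
Drinfeld--Sokolov reduction with respect to the grading by $x$. We denote by
$\tW(\s,f;\psi)$ the reduction of the universal affine vertex algebra of
shifted level $\psi\ne0$. It is a vertex operator superalgebra, with simple
quotient $\W(\s,f;\psi)$.

\begin{thm}[\cite{KRW,KW1,DSK}]\label{thm:KW}
$(1)$ $\tW(\s,f;\psi)$ is freely generated by a copy of $\s^f$. The lowest
vector of a $d$-dimensional $\mf{sl}_2$-summand of $\s$ gives a generator of
weight $(d+1)/2$.

$(2)$ The generators of weight one are primary currents for $\s^\natural$, and
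\[
a_{(1)}b=\psi(a|b)-\kappa_{\s^f}(a,b).
\]

$(3)$ Zhu's $C_2$-algebra of $\tW(\s,f;\psi)$ is the Poisson algebra of
functions on the Slodowy slice $f+\s^{f^+}$. A current $a$ corresponds to the
function $(a|\,\cdot\,)$.
\end{thm}

The generators can be chosen equivariantly for any linearly reductive group
centralizing the triple. The Poisson structure in (3) is the transverse one
\cite{GG}. That is, suppose that $y_1,y_2\in\s$ restrict on $\s^{f^+}$ to the
differentials of $F_1,F_2$ at a point $\xi$ of the slice, and that
$[\xi,y_1]\in\s^{f^+}$. Then
\begin{equation}\label{eq:dirac}
\{F_1,F_2\}(\xi)=([\xi,y_1]\,|\,y_2).
\end{equation}

\subsection{Reduction of modules}
Let $\g$ be $\mf{gl}_n$ or a simple Lie algebra, and let $Y$ be a $\wg$-module
as in Lemma \ref{lem:inv}. The space $H_f(Y)$ is the cohomology of
$Y\otimes\Lambda$, where $\Lambda$ is the algebra of charged and neutral
ghosts. Let $Y|_f$ be the quotient of $Y$ by the images of the operators
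$a_{(-1)}-(f|a)$ and $a_{(-j)}$, for $a\in\g$ and $j\ge2$. It is graded by
$L(0)-x_{(0)}$. Projecting to $Y|_f$ and taking the vacuum coefficient in
$\Lambda$ kills coboundaries. This gives a graded map $\ev:H_f(Y)\to Y|_f$,
which commutes with $L(-1)$.

\begin{thm}[\cite{A1}, see also \cite{A2}]\label{thm:Ar}
$(1)$ The cohomology is concentrated in degree $0$, and $H_f$ is exact.

$(2)$ If $Y$ is finitely generated, then $\ev$ is surjective. Its kernel is the
sum of the spaces $w_{(-j)}H_f(Y)$, where $j\ge1$ and $w$ runs over the
generators of $\tW(\g,f;\psi)$.

$(3)$ Let the level $k$ be admissible with denominator $d$, and let $r^\vee$ be
the lacing number. If $d$ is prime to $r^\vee$, then $H_f(L(\g;\psi))\ne0$
exactly when $(\operatorname{ad}f)^{2d}=0$. Otherwise it is nonzero exactly
when $f^{2d/r^\vee}=0$ on the simple module whose highest weight is the highest
short root.
\end{thm}

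In \cite{A1,A2} the $C_2$-quotient of $H_f(Y)$ is identified with the
restriction of $Y/t^{-2}\g[t^{-1}]Y$ to the Slodowy slice. Part (2) is the
fibre of that statement at $f$.

If $Y$ is the Weyl module with top $Y_0$, then $Y|_f=Y_0$. By the Sugawara
formula,
\begin{equation}\label{eq:transl}
L(-1)\text{ acts on }Y|_f=Y_0\text{ as }f/\psi .
\end{equation}

\subsection{The Jordan type $(q^m,1^s)$}
We assume the following for the rest of the paper.

\begin{hyp}\label{hyp:W}
$(1)$ $V$ has type $\ep$ and dimension $n$, and $\g=\g(V)$ is $\mf{gl}_n$
$(n\ge2)$, $\mf{so}_n$ $(n\ge5)$ or $\mf{sp}_n$ $(n\ge2$ even$)$.

$(2)$ $\psi=p/q$, with $p$, $q$ coprime positive integers, is the shifted level
of an admissible level. We put $\ce=(-1)^{q-1}\ep$ and $r=p-n+\ep+\ce$.

$(3)$ $V=(\C^q\otimes M)\oplus V'$. Here $\C^q$ is the simple
$\mf{sl}_2$-module, and $M$, $V'$ are purely even classical spaces of types
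$\ce$, $\ep$ and dimensions $m\ge1$, $s\ge0$. The triple $\{f^+,2x,f\}$ acts
through $\C^q$.

$(4)$ $\psi'=\psi-m$ is nonzero.
\end{hyp}

Recall from \cite{KW2} that $k$ is admissible exactly when the numerator of
$k+h^\vee$ is at least $h^\vee$ if $(d,r^\vee)=1$, and at least the Coxeter
number otherwise. In each row of the table in the introduction, this says that
$r\ge0$ or $r=\ce=-1$. So there is a classical space $U$ of type $\ce$ and
dimension $r$. We write
\begin{gather*}
G=G(V),\quad G'=G(V'),\quad H=G(U),\quad G^\natural=G(M)\times G',\\
\W=\W(\g,f;\psi),\qquad \F=\F(M,U),
\end{gather*}
and $N=N_V$, $N'=N_{V'}$, $R=N_U$. Then $p=N+R$ and $\psi'=p'/q$, where
$p'=N'+R$ is prime to $q$. If $p'<0$, then one of $V'$, $U$ is zero and
$\g'=\h=0$. So Lemma \ref{lem:inv} applies to $G'\times H$ at shifted level
$\psi'$ in all cases.

Since $f^q=0$ on $V$, we have $f^{2q}=0$ on $\End V$. Moreover $d=q$, except
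that $d=2q$ for $\mf{sp}_n$ with $p$ odd. The short root module is $V$ in type
$B$, and it is contained in $\End V$ in type $C$. Hence
Theorem \ref{thm:Ar}(3) gives
\begin{equation}\label{eq:nonzero}
H_f(L(\g;\psi))\ne0 .
\end{equation}

Let $q\ge2$. By Theorem \ref{thm:KW}, the generators of $\W$ and their weights
are
\begin{equation}\label{eq:gens}
\g':\ 1,\qquad \End_jM:\ j\quad(1\le j\le q),\qquad E(M,V'):\ (q+1)/2 .
\end{equation}
By \eqref{eq:End} and \eqref{eq:kE}, the currents of $\g'$ have shifted level
$\psi'$. For $a,a_1,a_2\in\g(M)$ and $b\in\g'$ the same formulas give
\begin{equation}\label{eq:levelM}
(a_1)_{(1)}a_2=r(a_1|a_2)+q\tr a_1\tr a_2,\qquad a_{(1)}b=\tr a\tr b .
\end{equation}
Here the form and the traces are those of $M$ and $V'$, and we used
\[
q\psi-s-\sum_{j=1}^q\big(m+2(-1)^j\ce\big)=r .
\]

\begin{prop}\label{prop:c}
The central charge $c_\W$ of $\W$ satisfies
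\[
c_\W+c(U,\psi)=\eta mr+c(V',\psi')+c(U,\psi').
\]
\end{prop}

The computation is given in Appendix \ref{app}.

\section{Fermions of weight $q/2$ and their reduction}\label{sec:ext}

In this section $q\ge2$, $E=E(V,U)$ and $\kk=\g\oplus\h$.

\subsection{Construction}
Put $X=V\oplus\Pi(\C^{q-1}\otimes U)$. For $\ep=0$ let $\s=\mf{gl}(X)$. For
$\ep\ne0$, the form on $\C^{q-1}\otimes U$ has sign $(-1)^q\ce=-\ep$. So $X$ is
orthosymplectic, and we let $\s=\mf{osp}(X)$. Let $\{f_1^+,2x_1,f_1\}$ be the
triple which acts through $\C^{q-1}$, and set
\[
\tA=\tW(\s,f_1;\Psi),\qquad \Psi=\psi-r .
\]
Here $\Psi\ne0$, since $\psi$ is not an integer. For $\ep=0$ we have
$\dim X=q\Psi\ne0$.

The group $G\times H$ acts on $\tA$. The off-diagonal part of $\s$ is
$\Pi E\otimes\C^{q-1}$. So the generators of $\tA$ and their weights are
\begin{equation}\label{eq:gensA}
\g:\ 1,\qquad \End_jU:\ j\quad(1\le j\le q-1),\qquad \Pi E:\ q/2 .
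\end{equation}
The form of $\s$ restricts on $\h$ to $-(q-1)(\,\cdot\,|\,\cdot\,)$. By
Theorem \ref{thm:KW}(2), \eqref{eq:End} and \eqref{eq:kE}, the currents of $\g$
have shifted level $\Psi+r=\psi$. For $a\in\g$ and $b,b_1,b_2\in\h$ we obtain
\[
a_{(1)}b=-\tr a\tr b,\qquad
(b_1)_{(1)}b_2=(\psi-r+2\ce)(b_1|b_2)+(q-1)\tr b_1\tr b_2,
\]
because
\[
-(q-1)\Psi+n-\sum_{j=1}^{q-1}\big(r+2(-1)^j\ce\big)=\psi-r+2\ce .
\]

For $\ep=0$ we modify the currents of $\h$. The central current $I=\id_X$
satisfies $I_{(1)}a=\Psi\tr a$, $I_{(1)}b=-(q-1)\Psi\tr b$ and
$I_{(1)}I=q\Psi^2$. Replace $b$ by $b+(\tr b)I/\Psi$. This makes $a_{(1)}b$
zero and changes the coefficient $q-1$ above to $1$. In all cases we now have
an action of $G\times H$ on $\tA$ of shifted level $\psi$.

Let $\widehat A$ be the simple quotient of $\tA$, which is self-dual. Let
$A\subset\widehat A$ be the subalgebra generated by $\kk$ and $\Pi E$.

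\begin{lem}\label{lem:A}
$A$ satisfies Hypothesis \ref{hyp:A}.
\end{lem}

\begin{proof}
Consider the subspace of $\tA$ on which $-1\in G$ acts by $-1$. By
\eqref{eq:gensA} its lowest weight space is $\Pi E$, which therefore consists
of singular vectors. Its part of weight $q/2+1$ is spanned by the vectors
$L(-1)e$ and $a_{(-1)}e$ with $a\in\kk$ and $e\in\Pi E$.

The vector $T=\om-\om_\kk$ is quasi-primary and commutes with the currents. By
\eqref{eq:casimir} the Sugawara weight of $e$ is $(N+R)/2\psi=q/2$, so
$T_{(j)}e=0$ for $j\ge1$. Hence $T_{(2)}$ kills $L(-1)e$ and $a_{(-1)}e$. By
adjointness $T_{(0)}e$ lies in the radical of the form, and so it vanishes in
$\widehat A$. Thus $T$ commutes with $A$, and $\om_\kk$ is a conformal vector
of $A$ which gives the same grading as $\om$.
\end{proof}

\subsection{Reduction}
We apply $H_f$ with respect to the currents of $\g$. The kernel of $f^+$ on
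$\Pi E$ is $\Phi\oplus E'$, where $\Phi\cong\Pi E(M,U)$ has $x$-eigenvalue
$(q-1)/2$ and $E'=\Pi E(V',U)$ has $x$-eigenvalue $0$. For $e\in\Phi$ the
vector $e\otimes\1$ is a cocycle, of weight $q/2-(q-1)/2=1/2$.

\begin{lem}\label{lem:fermions}
$H_f(A)$ is a vertex operator superalgebra. Its weight $1/2$ subspace is
$\Phi$, and $\Phi$ generates a copy of $\F$.
\end{lem}

\begin{proof}
Filter $\tA$ by the $\wg$-submodules generated by the vectors of weight at most
$\Delta$. The successive quotients are quotients of Weyl modules, whose tops
are the weight spaces of $\tA/\wg_-\tA$. The latter space is spanned by
monomials in the generators $\Pi E$, $\End_jU$ and their derivatives. On these
generators $L(0)-x_{(0)}$ has eigenvalues at least $1/2$, with equality only on
$\Phi$. By Theorem \ref{thm:Ar}, $H_f(\tA)$ is therefore
$\frac12\Z_{\ge0}$-graded with finite dimensional weight spaces. Its spaces of
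weight $0$ and $1/2$ are spanned by $\1$ and by $\Phi$.

By exactness, $H_f(A)$ is a subalgebra of the quotient $H_f(\widehat A)$ of
$H_f(\tA)$. It is nonzero by \eqref{eq:nonzero}, because $L(\g;\psi)$ is a
subquotient of $A$. For $e,e'\in\Phi$ write
$e_{(0)}e'=\langle e,e'\rangle\1$ in $H_f(\tA)$. It remains to show that this
form is nondegenerate.

The point $\xi=f_1+f$ lies on the Slodowy slice of $f_1$. By
Theorem \ref{thm:KW}(3), evaluation at $\xi$ is a linear form on $\tA$ which
factors through $\tA|_f$. Composing it with $\ev$ gives
$\langle e,e'\rangle=\{e,e'\}(\xi)$. Choose a basis $u_0,\dots,u_{q-2}$ of
$\C^{q-1}$ with $f_1u_0=0$ and $f_1u_j=u_{j-1}$. The generator $e$ is the
linear function $(e\otimes u_0|\,\cdot\,)$ on the slice. Put
\[
y_e=\sum_{j=0}^{q-2}(-f)^je\otimes u_j .
\]
The terms with $j>0$ are orthogonal to $\s^{f_1^+}$, and
$[\xi,y_e]=-(-f)^{q-1}e\otimes u_{q-2}$ lies in $\s^{f_1^+}$. So
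\eqref{eq:dirac} yields
\[
\langle e,e'\rangle=\pm\big(f^{q-1}e\otimes u_{q-2}\,\big|\,e'\otimes u_0\big).
\]
This is nondegenerate, since $f^{q-1}$ maps the highest $x$-eigenspace of $E$
isomorphically onto the lowest one.
\end{proof}

Let $B$ be the simple quotient of $H_f(A)$. The group $G^\natural\times H$ acts
on $B$, and $H$ acts with shifted level $\psi$. The conformal vector of $B$ is
$\om_\W+\om_\h$, where $\om_\W$ comes from $\tW(\g,f;\psi)$.

\begin{lem}\label{lem:B}
$B$ is self-dual, and $B^{H[[t]]}=\W$.
\end{lem}

\begin{proof}
The projection of Lemma \ref{lem:inv}(1) commutes with $\wg$, so
$H_f(A)^{H[[t]]}=H_f(A^{H[[t]]})$. By Theorem \ref{thm:commutant} and the
exactness of both functors, $B^{H[[t]]}$ is the image of $\tW(\g,f;\psi)$.

The map $L(1):B_1\to\C\1$ is $H$-invariant. By Lemma \ref{lem:inv}(1), $B_1^H$
is contained in $(B^{H[[t]]})_1+\h$, which consists of primary currents. Hence
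$L(1)B_1=0$. Now $B^{H[[t]]}$ is simple by Lemma \ref{lem:inv}(2).
\end{proof}

\section{Identification of the two cosets}\label{sec:id}

We continue to assume $q\ge2$ until Theorem \ref{thm:main}. By
Lemma \ref{lem:fermions} we have $B=\F\otimes B'$, and $(B',\om')$ is
self-dual. For a current $a$ of $G^\natural\times H$, the difference
$a^\circ=a-a^\F$ lies in $B'$, where $a^\F=0$ for $a\in\g'$. By
\eqref{eq:kE}, these differences define an action of $K'=G'\times H$ on $B'$ of
shifted level $\psi'$. We denote the space of its currents by $\kk'$.

\begin{lem}\label{lem:conformal}
We have $\om'=\om_{\kk'}$. Moreover, for $a\in\g(M)$,
\begin{equation}\label{eq:currents}
a=a^\F+(\tr a)(\id_{V'}+\id_U^\circ)/\psi' .
\end{equation}
\end{lem}

\begin{proof}
Let $Z=(B')^{K'[[t]]}$. The form is nondegenerate on $Z$ by
Lemma \ref{lem:inv}, and $Z\subset\W$ by Lemma \ref{lem:B}. For
$a,a_1,a_2\in\g(M)$ and $b\in\g'$ or $b\in\h$, formulas \eqref{eq:kE} and
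\eqref{eq:levelM} give
\[
(a_1^\circ)_{(1)}a_2^\circ=q\tr a_1\tr a_2,\qquad
a^\circ_{(1)}b^\circ=\tr a\tr b .
\]
For $\ep=0$ we have $s+r=q\psi'$. It follows in all types that the difference
of the two sides of \eqref{eq:currents} lies in $Z_1$ and is orthogonal to the
currents of $\g^\natural=\g(M)\oplus\g'$. These currents span $\W_1$, which
contains $Z_1$. So the difference is zero.

By \eqref{eq:currents}, $Z$ commutes with the currents of $\g^\natural$. Hence
it is orthogonal to $\wg^\natural_-\W$, and it embeds in
$\W/\wg^\natural_-\W$. By \eqref{eq:gens}, the $G^\natural$-invariants of
weight two in this quotient are spanned by $\id_M\in\End_2M$. Thus
$Z_2^{G(M)}$ has dimension at most one, and the form is nondegenerate on it.
This space contains the Virasoro vector $\om'-\om_{\kk'}$, whose central charge
is zero by Proposition \ref{prop:c}. That vector has norm zero, so it vanishes.
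\end{proof}

By Lemma \ref{lem:conformal} and \eqref{eq:casimir}, the conformal weights of
$B'/\wk'_-B'$ have the form $qC/2p'$ with $C\in\Z$. The same holds for the
weights of singular vectors in any $\wk'$-module quotient of $B'$. These
weights lie in $\frac12\Z$, and $p'$ is prime to $q$. Therefore
\begin{equation}\label{eq:gap}
\text{all these weights lie in }\tfrac q2\Z .
\end{equation}

As a $\wk$-module, $A^1$ is generated by $\Pi E$. Let $\mathcal N$ be the image
of $H_f(A^1)$ in $B$. Apply Theorem \ref{thm:Ar}(2) to the Weyl module of $\wg$
with top $\Pi E$, and lift $\Phi\oplus E'$ to its reduction, respecting the
grading and the action of $G^\natural\times H$. We keep the names $\Phi$ and
$E'$ for the images in $B$. Since $\Pi E=\sum_if^i(\Phi\oplus E')$, it follows
from \eqref{eq:transl} that $\mathcal N$ is spanned by the vectors
\begin{equation}\label{eq:span}
u\,w^1_{(-j_1)}\cdots w^d_{(-j_d)}\big((\om_\W)_{(0)}\big)^iy .
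\end{equation}
Here $u\in\mathcal U(\wh_-)$, the $w^1,\dots,w^d$ are generators of $\W$,
$j_1,\dots,j_d\ge1$, and $y\in\Phi\oplus E'$.

By \eqref{eq:gap}, the vectors of $B'$ of weight less than $q/2$ lie in the
subalgebra generated by $\kk'$. In particular they are fixed by $-1\in G'$.
This element acts by $-1$ on $E'\subset B_{q/2}$. Hence $E'$ lies in $B'$ and
consists of singular vectors. Let $A'\subset B'$ be the subalgebra generated by
$\kk'$ and $E'$. If $p'>0$, then $A'$ satisfies Hypothesis \ref{hyp:A} for $V'$
and $U$. If $p'<0$, then $A'=\C\1$. In both cases $G(M)$ acts trivially on
$A'$.

\begin{lem}\label{lem:contained}
$\W\subset\F\otimes A'$.
\end{lem}

\begin{proof}
The algebra $D=\F\otimes A'$ contains $\Phi$, $E'$ and the currents of $\h$. By
Lemma \ref{lem:conformal} it also contains $\om_\W$ and $\W_1$. Let $w$ be one
of the generators \eqref{eq:gens}, of weight $\Delta>1$. Assume inductively
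that $D$ contains all vectors of $\W$ of smaller weight. Let $\bar w$ be the
image of $w$ in the $D$-module $B/D=\F\otimes(B'/A')$.

For $e\in\Phi$ and $j\ge0$, the vector $e_{(j)}w$ is represented by a cocycle
in $A^1\otimes\Lambda$. So it lies in $\mathcal N$, and its weight is less than
$\Delta$. By \eqref{eq:span} it lies in $D$. Thus all annihilation operators of
$\F$ kill $\bar w$, that is, $\bar w\in\1\otimes(B'/A')$.

Next, $\h[t]$ kills $w$, and $t\g'[t]$ maps $w$ into $D$ by induction. So
$\bar w$ is an $\h$-invariant singular vector for $\wk'$. Suppose that
$\bar w\ne0$. If $w\in\End_jM$, then $\bar w$ is $\kk'$-invariant, and
Lemma \ref{lem:conformal} gives $\Delta=0$, which is false. If $w\in E(M,V')$,
then $\Delta=(q+1)/2$, which contradicts \eqref{eq:gap}. Hence $w\in D$.
\end{proof}

\begin{thm}\label{thm:main}
Assume Hypothesis \ref{hyp:W}, with any $q\ge1$.

$(1)$ There is an isomorphism of vertex operator algebras
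\[
\W(\g,f;\psi)\cong\big(\F(M,U)\otimes A'\big)^{H[[t]]},
\]
where $A'$ satisfies Hypothesis \ref{hyp:A} for $V'$ and $U$ if $p'>0$, and
$A'=\C\1$ if $p'<0$.

$(2)$ If $H\ne O_2$, there is an isomorphism of vertex operator algebras
\[
\W(\g,f;\psi)^{G'[[t]]}\cong\big(\F(M,U)\otimes L(\h;\psi-m)\big)^{H[[t]]}.
\]

Both isomorphisms are $G(M)$-equivariant, and in $(1)$ the currents of $\g(M)$
are given by \eqref{eq:currents}.
\end{thm}

\begin{proof}
For $q\ge2$, part (1) follows from Lemmas \ref{lem:B} and
\ref{lem:contained}. For $q=1$ we have $f=0$ and $V=M\oplus V'$. By
Example \ref{ex:free}, Theorem \ref{thm:commutant} and
Lemma \ref{lem:inv}(2), $\W=A(V,U)^{H[[t]]}$. Moreover
$A(V,U)=\F\otimes A'$ with $A'=A(V',U)$, which we read as $\C\1$ if $p'<0$.
Formula \eqref{eq:currents} holds by the definition of the currents.

For (2), part (1) gives
$\W^{G'[[t]]}\cong(\F\otimes(A')^{G'[[t]]})^{H[[t]]}$. By
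Theorem \ref{thm:commutant}, with the two spaces interchanged, $(A')^{G'[[t]]}$
is generated by the currents of $\h$. So it maps onto $L(\h;\psi')$. By
Lemma \ref{lem:inv}(1) we obtain a surjection
\[
\W^{G'[[t]]}\longrightarrow\big(\F\otimes L(\h;\psi')\big)^{H[[t]]}.
\]
Its source is simple by Lemma \ref{lem:inv}(2), so it is an isomorphism.
\end{proof}

\begin{rmk}
For $H=O_2$, part (2) holds with $L(\h;\psi')$ replaced by its conformal
extension $(A')^{G'[[t]]}$. The extension can be proper. For $q=s=1$ it is the
even part of two free fermions, which is the lattice algebra $V_{2\Z}$.
\end{rmk}

We now state the result in type $A$ without the extra Heisenberg field.
Subscripts denote ordinary levels.

\begin{cor}\label{cor:A}
Let $r\ge2$, and let $\kappa=-r+(r+s)/q$ be any admissible level of
$\mf{sl}_r$, where $s\ge0$ and $(r+s,q)=1$. Let $m=m_1+\dots+m_d$ be a sum of
positive integers, with $d\ge1$. Put $n=qm+s$, assume $n\ge2$, and let
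$k=-n+(n+r)/q$. Let $f\in\mf{sl}_n$ have Jordan type $(q^m,1^s)$, and let
\[
\mf l=\mf{sl}_n\cap(\mf{gl}_{m_1}\oplus\dots\oplus\mf{gl}_{m_d}\oplus\mf{gl}_s).
\]
Then
\[
\W_k(\mf{sl}_n,f)^{\mf l[t]}\cong
\big(L_\kappa(\mf{sl}_r)\otimes L_{m_1}(\mf{sl}_r)\otimes\dots\otimes
L_{m_d}(\mf{sl}_r)\big)^{\mf{sl}_r[t]} .
\]
\end{cor}

\begin{proof}
Take the invariants of $\bigoplus_i\mf{gl}_{m_i}[t]$ in
Theorem \ref{thm:main}(2). On the left this also removes the Heisenberg factor
of $\W(\mf{gl}_n,f;\psi)$. On the right, by \eqref{eq:currents}, we take the
commutant of the diagonal $\mf{sl}_r$ and of the currents
\[
a^\F+(\tr a)\id_U^\circ/\psi'\quad(a\in\mf{gl}_{m_i}),\qquad
\id_U^\circ-\id_M^\F .
\]
Since $1+m/\psi'\ne0$, these span the same space as $\id_U^\circ$ and the
$a^\F$. The commutant of $\id_U^\circ$ in $L(\mf{gl}_r;\psi')$ is
$L_\kappa(\mf{sl}_r)$. The commutant of $\mf{gl}_{m_i}$ in $\F(\C^{m_i},U)$ is
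$L_{m_i}(\mf{sl}_r)$ \cite{Fr}.
\end{proof}

For $d=1$, the corollary realizes the diagonal coset
$(L_\kappa(\mf{sl}_r)\otimes L_m(\mf{sl}_r))^{\mf{sl}_r[t]}$ as an affine coset
of a simple $W$-algebra, for every admissible $\kappa$ and every $m\ge1$. The
only case left out by $n\ge2$ is the trivial coset with $\kappa=0$ and $m=1$.

For $s\le1$ the algebra $\W_k(\mf{sl}_n,f)$ is exceptional, and hence rational
and $C_2$-cofinite \cite{A1,AvE}. If moreover all $m_i=1$, then $\mf l$ is a
Cartan subalgebra of its weight one space. The corollary then identifies the
parafermion algebra of $\W_k(\mf{sl}_n,f)$ with
\[
\big(L_\kappa(\mf{sl}_r)\otimes
L_1(\mf{sl}_r)^{\otimes m}\big)^{\mf{sl}_r[t]} .
\]
For $m=1$ this coset is $\W_{r+s,r+s+q}(\mf{sl}_r)$ by \cite{ACL2}, and the
case $q=s=1$ is \eqref{eq:ALY}.

The orthogonal and symplectic analogue is as follows.

\begin{cor}\label{cor:BCD}
Assume Hypothesis \ref{hyp:W}, with $\ep\ne0$ and $\h$ nonabelian. Then
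\[
\W(\g,f;\psi)^{G^\natural[[t]]}\cong
\big(L(\h;m+r-2\ce)\otimes L(\h;\psi-m)\big)^{H[[t]]}.
\]
\end{cor}

\begin{proof}
We have $m+r-2\ce>0$. By Example \ref{ex:free}, Theorem \ref{thm:commutant} and
Lemma \ref{lem:inv}(2), $\F^{G(M)[[t]]}=L(\h;m+r-2\ce)$. Now take
$G(M)[[t]]$-invariants in Theorem \ref{thm:main}(2).
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:c}}\label{app}

Let $\g=\bigoplus_j\g_j$ be the grading by $x$, and choose positive roots so
that $x$ is dominant. By \cite{KRW,KW2},
\[
c_\W=\dim\g_0-\tfrac12\dim\g_{1/2}-\frac{12}{\psi}|\rho-\psi x|^2
=\chi-\frac{12|\rho|^2}{\psi}-12\psi|x|^2,
\]
where $\chi=\dim\g_0-\frac12\dim\g_{1/2}+12\sum_{j>0}j\dim\g_j$. A simple
$\mf{sl}_2$-summand of dimension $d$ contributes $(3d^2-1)/2$ to $\chi$.

Apart from $\g'$, the algebra $\g$ has $2\eta ms$ summands of dimension $q$,
and $\dim\End_jM$ summands of dimension $2j-1$ for each $1\le j\le q$. We have
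\[
\sum_{j=1}^q(6j^2-6j+1)=2q^3-q,\qquad
\sum_{j=1}^q(-1)^j(6j^2-6j+1)=1+(-1)^q(3q^2-1).
\]
Using \eqref{eq:End} and $(-1)^q\ce=-\ep$, we obtain
\[
\chi=\dim\g'+\eta m\big(m(2q^3-q)+N'(3q^2-1)+\ce\big).
\]
Also $12\psi|x|^2=\eta m(q^2-1)(N+R)$. By \eqref{eq:sug},
\[
\frac{12}{\psi}\big(|\rho_V|^2+|\rho_U|^2\big)=\eta q(N^2-NR+R^2-1),
\]
and the same holds with $V'$, $N'$, $\psi'$ in place of $V$, $N$, $\psi$. Since
$N=N'+qm$, the difference of the two sides in Proposition \ref{prop:c} is
$\eta m$ times
\[
m(2q^3-q)+N'(3q^2-1)+\ce-(q^2-1)(N'+qm+R)-q^2(2N'+qm-R)-r .
\]
The coefficients of $m$ and $N'$ vanish, and the remainder is $\ce+R-r=0$.
\qed

\begin{thebibliography}{CKLSS}

\bibitem[AMP]{AMP} D. Adamovi\'c, P. M\"oseneder Frajria and P. Papi, New
approaches for studying conformal embeddings and collapsing levels for
$W$-algebras, arXiv:2203.08497.

\bibitem[AMPP]{AMPP} D. Adamovi\'c, P. M\"oseneder Frajria, P. Papi and
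O. Per\v{s}e, Conformal embeddings in affine vertex superalgebras,
Adv. Math. 360 (2020); arXiv:1903.03794.

\bibitem[A1]{A1} T. Arakawa, Associated varieties of modules over Kac--Moody
algebras and $C_2$-cofiniteness of $W$-algebras, Int. Math. Res. Not. (2015),
11605--11666.

\bibitem[A2]{A2} T. Arakawa, Rationality of $W$-algebras: principal nilpotent
cases, Ann. of Math. 182 (2015), 565--604.

\bibitem[ACK]{ACK} T. Arakawa, T. Creutzig and K. Kawasetsu, On lisse
non-admissible minimal and principal $W$-algebras, preprint, 2024.

\bibitem[ACL1]{ACL1} T. Arakawa, T. Creutzig and A. R. Linshaw, Cosets of
Bershadsky--Polyakov algebras and rational $W$-algebras of type $A$,
arXiv:1511.09143.

\bibitem[ACL2]{ACL2} T. Arakawa, T. Creutzig and A. R. Linshaw, $W$-algebras as
coset vertex algebras, Invent. Math. 218 (2019), 145--195.

\bibitem[AvE]{AvE} T. Arakawa and J. van Ekeren, Rationality and fusion rules
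of exceptional $W$-algebras, J. Eur. Math. Soc. 25 (2023).

\bibitem[AvEM]{AvEM} T. Arakawa, J. van Ekeren and A. Moreau, Singularities of
nilpotent Slodowy slices and collapsing levels of $W$-algebras, Forum Math.
Sigma 12 (2024).

\bibitem[ALY]{ALY} T. Arakawa, C. H. Lam and H. Yamada, Parafermion vertex
operator algebras and $W$-algebras, arXiv:1701.06229.

\bibitem[CFLN]{CFLN} T. Creutzig, J. Fasquel, A. R. Linshaw and S. Nakatsuka,
On the structure of $W$-algebras in type $A$, arXiv:2403.08212.

\bibitem[CGY]{CGY} T. Creutzig, T. Gannon and J. Yang, Classification and VOA
reconstruction of braided fusion categories of type $\mf{sl}_N$,
arXiv:2611.41450.

\bibitem[CH]{CH} T. Creutzig and Y. Hikida, Rectangular $W$-(super)algebras and
their representations, arXiv:1906.05868.

\bibitem[CHU]{CHU} T. Creutzig, Y. Hikida and T. Uetoko, Rectangular
$W$-algebras of types $so(M)$ and $sp(2M)$ and dual coset CFTs,
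arXiv:1906.05872.

\bibitem[CKL1]{CKL1} T. Creutzig, V. Kovalchuk and A. R. Linshaw, Generalized
parafermions of orthogonal type, arXiv:2010.02303.

\bibitem[CKL2]{CKL2} T. Creutzig, V. Kovalchuk and A. R. Linshaw, Building
blocks for $W$-algebras of classical types, preprint, 2024.

\bibitem[CKL3]{CKL3} T. Creutzig, V. Kovalchuk and A. R. Linshaw, New universal
vertex algebras as glueings of the basic ones, arXiv:2512.19508.

\bibitem[CKLSS]{CKLSS} T. Creutzig, V. Kovalchuk, A. R. Linshaw, A. Song and
U. R. Suh, $D_4$-ality of $\mathcal N=2$ $W$-superalgebras, arXiv:2612.08865.

\bibitem[CL1]{CL1} T. Creutzig and A. R. Linshaw, Trialities of $W$-algebras,
Camb. J. Math. 10 (2022), 69--194.

\bibitem[CL2]{CL2} T. Creutzig and A. R. Linshaw, Trialities of orthosymplectic
$W$-algebras, arXiv:2102.10224.

\bibitem[DSK]{DSK} A. De Sole and V. G. Kac, Finite vs affine $W$-algebras,
Jpn. J. Math. 1 (2006), 137--261.

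\bibitem[Fr]{Fr} I. B. Frenkel, Representations of affine Lie algebras, Hecke
modular forms and Korteweg--de Vries type equations, Lecture Notes in Math. 933
(1982), 71--110.

\bibitem[GG]{GG} W. L. Gan and V. Ginzburg, Quantization of Slodowy slices,
Int. Math. Res. Not. (2002), 243--255.

\bibitem[GNO]{GNO} P. Goddard, W. Nahm and D. Olive, Symmetric spaces,
Sugawara's energy momentum tensor in two dimensions and free fermions,
Phys. Lett. B 160 (1985), 111--116.

\bibitem[GS]{GS} P. Goddard and A. Schwimmer, Factoring out free fermions and
superconformal algebras, Phys. Lett. B 214 (1988), 209--214.

\bibitem[Has]{Has} K. Hasegawa, Spin module versions of Weyl's reciprocity
theorem for classical Kac--Moody Lie algebras, Publ. RIMS 25 (1989), 741--828.

\bibitem[JL]{JL} C. Jiang and C. H. Lam, Level-rank duality for vertex operator
algebras of types $B$ and $D$, arXiv:1703.04889.

\bibitem[KRW]{KRW} V. G. Kac, S.-S. Roan and M. Wakimoto, Quantum reduction for
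affine superalgebras, Comm. Math. Phys. 241 (2003), 307--342.

\bibitem[KW1]{KW1} V. G. Kac and M. Wakimoto, Quantum reduction and
representation theory of superconformal algebras, Adv. Math. 185 (2004),
400--458.

\bibitem[KW2]{KW2} V. G. Kac and M. Wakimoto, On rationality of $W$-algebras,
Transform. Groups 13 (2008), 671--713.

\bibitem[Lam]{Lam} C. H. Lam, A level-rank duality for parafermion vertex
operator algebras of type $A$, Proc. Amer. Math. Soc. 142 (2014), 4133--4140.

\bibitem[Li]{Li} H. Li, Symmetric invariant bilinear forms on vertex operator
algebras, J. Pure Appl. Algebra 96 (1994), 279--297.

\bibitem[Lin]{Lin} A. R. Linshaw, Universal two-parameter $W_\infty$-algebra
and vertex algebras of type $W(2,3,\dots,N)$, Compos. Math. 157 (2021), 12--82.

\end{thebibliography}

\end{document}
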